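\documentclass{amsart}
\usepackage{amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}

\title[Foliations on symmetric spaces of maximal rank]{Singular Riemannian foliations on symmetric spaces of maximal rank}
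\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the singular Riemannian foliations with closed leaves on simply connected compact symmetric spaces of maximal rank: each of them is the orbit foliation of a group of isometries. Nothing is assumed about the codimension, the horizontal directions or the existence of sections. The same holds for all manifold submetries with connected fibers. We will also show that on these spaces an eigenfunction of the Laplacian whose square is again an eigenfunction must be a highest weight vector.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the classification of singular Riemannian foliations $(M,\fol)$ with closed leaves on a simply connected compact symmetric space $M$. The leaves of such a foliation are connected, mutually equidistant submanifolds. Hence the projection $M\to M/\fol$ is a {\it manifold submetry}, that is, a map onto a metric space which takes closed balls onto closed balls of the same radius, and whose fibers are smooth submanifolds. The foliation is {\it homogeneous} if its leaves are the orbits of a group of isometries, and {\it polar} if through each point there is a totally geodesic submanifold crossing all leaves, always at right angles.

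The main problem is to decide which foliations are homogeneous. Inhomogeneous ones exist on spheres (cf. \cite{FKM}, \cite{Radeschi}), on complex projective spaces (cf. \cite{DV}), on products of spheres (cf. \cite{Wang}) and on simple Lie groups (cf. \cite{KerinShankar}). Most of the positive results concern polar foliations. Liu and Radeschi proved in \cite{LiuRadeschi} that these are isoparametric, and that their regular leaves generate ancient mean curvature flows. Christ proved in \cite{Christ} that irreducible polar foliations with flat sections of dimension at least two are homogeneous. On irreducible spaces of higher rank, the sections of a nontrivial polar foliation are always flat, by work of Lytchak \cite{Lytchak} and Wiesendorf \cite{Wiesendorf}. The classification in rank one was completed in \cite{DMR}. Christ's theorem leaves out codimension one, which has been studied one space at a time (see, for example, \cite{Urbano} for $S^2\times S^2$).

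Without sections much less is known. Lin, Mendes and Radeschi \cite{LMR} extended the theorem of Liu and Radeschi by showing that every manifold submetry of $M$ has basic mean curvature, and deduced that it is algebraic. Starting from their work, we will solve the classification problem completely for a class of spaces which contains one member for each compact semisimple Lie algebra.

Write $M=G/K$, where $G$ is the universal cover of the identity component of the isometry group. One says that $M$ has {\it maximal rank} if its rank equals the rank of $G$. These spaces are the products of
\[
\frac{\SU(n)}{\SO(n)},\qquad \frac{\mathrm{Sp}(n)}{\mathrm{U}(n)},\qquad \frac{\SO(2n)}{\SO(n)\times \SO(n)},\qquad \frac{\SO(2n+1)}{\SO(n)\times \SO(n+1)}
\]
and of the exceptional spaces EI, EV, EVIII, FI and G, each factor being scaled arbitrarily. Our main result is the following:

\begin{theorem}\label{T:main}
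Let $M=G/K$ be a simply connected compact symmetric space of maximal rank. Then every singular Riemannian foliation of $M$ with closed leaves is homogeneous.

More generally, for every manifold submetry $M\to X$ there is a closed connected subgroup of $G$ whose orbits are the connected components of the fibers.
\end{theorem}

The examples above show that the hypothesis on $M$ cannot simply be dropped. We do not treat the other symmetric spaces, nor foliations with non-closed leaves.

Theorem \ref{T:main} settles two general questions for these spaces. One asks whether equidistant smooth leaves always form a smooth foliation (cf. Question 3.1 in \cite{AlexandrinoLytchak}). The other is the analogue of Grove's problem on Riemannian submersions from compact Lie groups (cf. Problem 5.4 in \cite{Grove}).

\begin{corollary}\label{C:submersions}
Let $M$ be as in Theorem \ref{T:main}. Then the fibers of a manifold submetry of $M$, if connected, form a singular Riemannian foliation. Every Riemannian submersion from $M$ with connected fibers is the quotient map of an isometric action.
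\end{corollary}

For polar foliations, including those of codimension one, we obtain:

\begin{corollary}\label{C:polar}
Let $\fol$ be a polar foliation with compact leaves on a simply connected symmetric space with non-negative curvature, whose compact factor has maximal rank. Then $\fol$ is the product of the orbit foliation of a polar action on the compact factor and an isoparametric foliation of the Euclidean factor.
\end{corollary}

On irreducible spaces of higher rank these actions are listed in \cite{Kollross} and \cite{KollrossLytchak}. It also follows that, in maximal rank, the ancient mean curvature flows found in \cite{LiuRadeschi} are flows through orbits.

Theorem \ref{T:main} will be deduced from a statement about functions. Let $\RR[M]$ be the algebra of finite sums of eigenfunctions of the Laplacian $\Delta$. Following \cite{MR} and \cite{LMR}, a subalgebra $A\subseteq \RR[M]$ containing the constants is called a {\it Laplacian algebra} if $\Delta A\subseteq A$.

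\begin{theorem}\label{T:algebra}
Let $M=G/K$ be as in Theorem \ref{T:main}, let $A\subseteq \RR[M]$ be a Laplacian algebra, and let $H\subseteq G$ be the subgroup fixing every element of $A$. Then the algebra of invariants $\RR[M]^H$ is a finitely generated $A$-module.
\end{theorem}

Thus a Laplacian algebra is, up to a finite extension, an algebra of invariants. To prove this, we move the generators of $A$ to infinity by the complexification of $G$. In the limit the lower order terms in their multiplication table disappear, and one is led to complex-valued functions all of whose powers are eigenfunctions. Our last result determines these functions. Here and below, the metric is extended complex bilinearly.

\begin{theorem}\label{T:eigen}
Let $M=G/K$ be as in Theorem \ref{T:main}. A non-zero smooth function $f:M\to\CC$ satisfies
\begin{equation}\label{E:eigen}
\Delta f=af,\qquad \langle\nabla f,\nabla f\rangle=bf^2
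\end{equation}
for some constants $a,b$ if and only if it is a highest weight vector for some Borel subgroup of the complexification of $G$.
\end{theorem}

Solutions of \eqref{E:eigen} were introduced by Gudmundsson and Sakovich \cite{GS} in order to construct harmonic morphisms, and examples on $\SU(n)/\SO(n)$ and $\mathrm{Sp}(n)/\mathrm{U}(n)$ were given in \cite{GSS}. If $\SU(n)/\SO(n)$ is realized as the set of symmetric matrices $x\in\SU(n)$, Theorem \ref{T:eigen} says that the solutions are the monomials in the leading principal minors of $gxg^t$, with $g\in \mathrm{SL}(n,\CC)$ fixed. This is where the rank matters. Already on $S^3\subset\CC^2$ every homogeneous holomorphic polynomial solves \eqref{E:eigen}, and on larger spheres there are further solutions (cf. \cite{Riedler}).

The proof does not use Jacobi fields or Tits buildings, and it does not rely on \cite{Christ}. Its algebraic tools are classical: Popov's contraction \cite{Popov}, the asymptotic cone of an orbit (cf. \cite{BorhoKraft}), and Hilbert's two arguments with the Reynolds operator and the null cone. The first of Hilbert's arguments was brought to Laplacian algebras in \cite{MR}.

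Section \ref{sec:Pre} fixes notation and recalls the results that we need. In Section \ref{sec:null} we prove Theorem \ref{T:eigen}. In Section \ref{sec:algebras} we construct suitable generators for a Laplacian algebra. In Section \ref{sec:hom} we study the limits of these generators, and prove Theorems \ref{T:algebra} and \ref{T:main} and the two corollaries.

\section{Preliminaries}\label{sec:Pre}

\subsection{Algebraicity theorem}

The passage from foliations to algebras is provided by the following result of Lin, Mendes and Radeschi (\cite{LMR}, Theorems A, B and 23). It applies to all compact symmetric spaces.

\begin{theorem}[Algebraicity theorem]\label{T:LMR}
Let $M\to X$ be a manifold submetry from a compact normal homogeneous space. Then the elements of $\RR[M]$ which are constant on the fibers form a Laplacian algebra, and this algebra separates the fibers.
\end{theorem}

\subsection{Functions on symmetric spaces of maximal rank}\label{SS:functions}

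From now on $M=G/K$ is as in Theorem \ref{T:main}, and $o=eK$. The group $K$ is the fixed point set of an involution $\theta$, with Cartan decomposition $\g=\fk\oplus\fp$, and the metric comes from an invariant inner product on $\g$. Fix a maximal abelian subspace $\fa\subseteq\fp$. By assumption $T=\exp\fa$ is a maximal torus of $G$, and $\theta$ acts on it by inversion. We have
\[
\fp=\fa\oplus\bigoplus_{\delta>0}\fp_\delta,\qquad \dim\fp_\delta=1,
\]
where $\delta$ runs over the positive roots of $G$. Every element of the Weyl group of $G$ has a representative in $K$.

Let $\bG,\bK,\bT$ be the complexifications, and $\bB\supset \bT$ the Borel subgroup given by the positive roots. By the Iwasawa decomposition, $\bK\bB$ is dense in $\bG$. Weights are real linear forms on $i\fa$, and $t^\nu$ is the value of a weight $\nu$ at $t\in\bT$. We write $\rho$ for half the sum of the positive roots, $Q$ for the root lattice, and $\nu\leq\lambda$ if $\lambda-\nu$ is a sum of positive roots. Every root belongs to a basis of $Q$. In particular roots are primitive in $Q$, and no root lies in $2Q$.

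The algebra $\CC[M]=\RR[M]\otimes\CC$ consists of the $G$-finite functions on $M$, or equivalently of the regular functions on $\bG/\bK$. The group $\bG$ acts on it by $(gf)(x)=f(g^{-1}x)$. We will use the following standard facts (for the first, see Chapter V, \S4 of \cite{Helgason}).
\begin{enumerate}
\item $\CC[M]=\bigoplus_{\lambda\in\Lambda}E_\lambda$, where $\Lambda$ is the set of doubles of dominant integral weights and $E_\lambda$ is irreducible with highest weight $\lambda$. The sum is $L^2$-orthogonal, and $\Delta$ acts on $E_\lambda$ as $|\rho|^2-|\lambda+\rho|^2$.
\item If $E_\nu$ occurs in the span of $E_\lambda E_\mu$, then $\nu-\lambda$ is a weight of $E_\mu$. In particular $\nu\leq\lambda+\mu$.
\item If $\nu<\lambda$ are dominant, then $\langle\nu,\rho\rangle<\langle\lambda,\rho\rangle$ and $|\nu+\rho|<|\lambda+\rho|$.
\item A weight $\nu$ of $E_\lambda$ with $|\nu|=|\lambda|$ is conjugate to $\lambda$ under the Weyl group.
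\end{enumerate}

Since $\bB o$ is dense in $\bG/\bK$, the highest weight vector $v_\lambda\in E_\lambda$ can be normalized by $v_\lambda(o)=1$. Then $v_\lambda v_\mu=v_{\lambda+\mu}$. The eigenvectors of the Borel subgroup $g\bB g^{-1}$ in $\CC[M]$ are the non-zero multiples of the functions $gv_\lambda$. We call such functions {\it extremal}. The extremal functions in $E_\lambda$ form the unique closed $\bG$-orbit $\OO_0$ in $\PP(E_\lambda)$. The $\bT$-fixed points of $\OO_0$ are the Weyl group translates of $[v_\lambda]$. As these are $K$-translates,
\begin{equation}\label{E:nonzero}
w(o)\neq0\quad\text{for every extremal weight vector } w.
\end{equation}

\subsection{The Cartan product}\label{SS:Cartan}

For $f\in E_\lambda$ and $h\in E_\mu$, let $f*h$ be the component of $fh$ in $E_{\lambda+\mu}$, and extend $*$ bilinearly. The algebra $(\CC[M],*)$ is the contraction of $\CC[M]$ studied in \cite{Popov}.

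For $f\in E_\lambda$ let $\hat f(g)$ be the coefficient of $v_\lambda$ in the weight decomposition of $g^{-1}f$. The resulting linear map $\CC[M]\to\CC[\bG]$ is injective and equivariant for left translations. Comparing the terms of weight $\lambda+\mu$ in $g^{-1}(fh)$ gives $\widehat{f*h}=\hat f\hat h$. Hence $(\CC[M],*)$ is an integral domain. It is finitely generated, because $\Lambda$ is a finitely generated monoid and $E_\lambda*E_\mu$ spans $E_{\lambda+\mu}$.

\begin{lemma}\label{L:factors}
Let $f_1,\dots,f_k\in\CC[M]$ be non-zero. If $f_1\cdots f_k$ or $f_1*\dots*f_k$ is an eigenvector of a Borel subgroup $\bB'$, then so is each $f_i$.
\end{lemma}

\begin{proof}
Both algebras embed equivariantly in $\CC[\bG]$. The connected group $\bB'$ preserves each irreducible component of the zero set of the product, and so it preserves the divisor of each factor. Since $\bG$ is semisimple, invertible regular functions on it are constant. Thus a regular function is determined by its divisor up to a scalar.
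\end{proof}

We call $\langle\lambda,\rho\rangle$ the {\it degree} of $\lambda\in\Lambda$, and the pair $(|\lambda|^2,\langle\lambda,\rho\rangle)$ its {\it type}. Only $\lambda=0$ has degree zero. Only finitely many $\lambda$ have degree below a given bound, so one can argue by induction on the degree. A function is {\it homogeneous} if the weights $\lambda$ of its non-zero components all have the same degree, and {\it pure} if they all have the same type. Pure functions are eigenfunctions of $\Delta$, and complex conjugation preserves types. By facts (2) and (3), for homogeneous $f,h$ we have
\begin{equation}\label{E:top}
fh=f*h+(\text{terms of lower degree}).
\end{equation}

\begin{lemma}\label{L:powers}
Let $f=\sum_{\lambda\in D}f_\lambda$, with $0\neq f_\lambda\in E_\lambda$, be an eigenfunction of $\Delta$. Let $D_0$ be the set of elements of $D$ with largest norm. Then for $m\geq2$ the function
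\[
p_m=\sum_{\lambda\in D_0}f_\lambda^{*m}
\]
is pure and non-zero, and it is the projection of $f^m$ to an eigenspace of $\Delta$.
\end{lemma}

\begin{proof}
Since $|\lambda+\rho|$ is constant on $D$, the elements of $D_0$ have the same type. This gives the first claim. The identity
\[
|m\lambda+\rho|^2=m|\lambda+\rho|^2+m(m-1)|\lambda|^2-(m-1)|\rho|^2
\]
shows that $|m\lambda+\rho|$ attains its maximum $c$ on $D$ exactly on $D_0$. If $f_{\lambda_1}\cdots f_{\lambda_m}$ has a non-zero component in $E_\nu$, then
\[
|\nu+\rho|\leq\Big|\sum_i\lambda_i+\rho\Big|=\Big|\frac1m\sum_i(m\lambda_i+\rho)\Big|\leq c .
\]
By fact (3) and strict convexity, equality holds throughout only if all $\lambda_i$ equal one $\lambda\in D_0$ and $\nu=m\lambda$. So $p_m$ is the sum of the components of $f^m$ with $|\nu+\rho|=c$.
\end{proof}

\section{Eigenfunctions whose powers are eigenfunctions}\label{sec:null}

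Call a non-zero $f\in E_\lambda$ {\it null} if $f^m\in E_{m\lambda}$ for all $m\geq1$. The null functions define a closed $\bG$-invariant subvariety of $\PP(E_\lambda)$, which contains $\OO_0$. The goal of this section is to show that it equals $\OO_0$.

There are three steps. We first treat products of $2$-spheres. Then we study null functions which are eigenvectors of a codimension one subtorus, by restricting them to such products. Finally we reduce the general case to this one.

\subsection{Products of $2$-spheres}

\begin{lemma}\label{L:spheres}
Let $u\neq0$ be a complex polynomial function on a product $S_1\times\dots\times S_k$ of round $2$-spheres. Suppose that the partial gradients satisfy $\langle\nabla_ju,\nabla_ju\rangle=\kappa_ju^2$ for constants $\kappa_j$. Then $u=c\prod_j\ell_j^{a_j}$, where $\ell_j$ is the restriction to $S_j\subset\RR^3$ of an isotropic complex linear form.
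\end{lemma}

\begin{proof}
We work on the complexified spheres. Each of them is the set of pairs $(z,w)\in\PP^1\times\PP^1$ with $z\neq w$, and its metric is a multiple of $dz\,dw/(z-w)^2$.

Let $k=1$. The equation says that $(z-w)^2u_zu_w$ is a constant multiple of $u^2$. Write $u=P(z,w)/(z-w)^a$, where $P$ has bidegree $(a,a)$ and is not divisible by $z-w$. We may assume that $a>0$, and choose the coordinate so that neither $z=\infty$ nor $w=\infty$ is a component of the curve $P=0$. Comparing orders of vanishing along an irreducible factor $F$ of $P$, we see that $F$ divides $F_zF_w$. Hence $F_z=0$ or $F_w=0$. Thus $P=p(z)q(w)$ with $p,q$ of degree $a$, and the equation says that
\[
\Big((z-w)\frac{p'(z)}{p(z)}-a\Big)\Big((z-w)\frac{q'(w)}{q(w)}+a\Big)
\]
is constant. If $p(z_0)=0$, the first factor has a pole along $z=z_0$, so the second factor vanishes there. This means $q=c(w-z_0)^a$. In particular $z_0$ is the only root of $p$. So $u$ is a multiple of $\ell^a$, where $\ell=(z-z_0)(w-z_0)/(z-w)$ is an isotropic linear form. Note that $\kappa_1=-a^2/r^2$, where $r$ is the radius, so $a$ is determined by $\kappa_1$.

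Let $k=2$, and let $\HH_a$ denote the space of spherical harmonics of degree $a$. By the first case $u\in\HH_a\otimes\HH_b$ for some $a,b$. Moreover, the non-zero functions $u(\cdot,y)$ and $u(x,\cdot)$ lie on the rational normal curves $\{[\ell^a]\}\subset\PP(\HH_a)$ and $\{[\ell^b]\}\subset\PP(\HH_b)$. Suppose that the tensor $u$ has rank at least two. Then $a,b\geq1$, and these functions fill dense subsets of the two curves. So they span $\HH_a$ and $\HH_b$, and $u$ defines an isomorphism $\HH_b^*\to\HH_a$. This isomorphism takes the evaluation at $y$ to $u(\cdot,y)$. The evaluations form a surface in $\PP(\HH_b^*)$, namely the $\mathrm{SL}(2,\CC)$-orbit of the line of weight zero. A surface cannot map injectively into a curve. Hence $u$ has rank one, as claimed.

For general $k$, the previous case shows that the line of $\ell_j$ does not depend on any one of the other variables. So it is constant.
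\end{proof}

\subsection{Null functions with a torus symmetry}

A $K$-invariant polynomial $p$ on $\fp$ extends to a $G$-invariant function on $TM\otimes\CC$, which we also denote by $p$.

\begin{lemma}\label{L:symbols}
Let $f\in E_\lambda$ be null. For every $K$-invariant polynomial $p$ on $\fp$, the function $p(\nabla f/f)$ is constant on $\{f\neq0\}$. Furthermore $\langle\nabla f,\nabla f\rangle=-|\lambda|^2f^2$.
\end{lemma}

\begin{proof}
We may assume that $p$ is homogeneous of degree $k$. Let $L$ be a $G$-invariant differential operator with principal symbol $p$ (cf. Chapter II, \S4 of \cite{Helgason}). Then $f^{-m}L(f^m)$ is a polynomial in $m$ whose coefficients are functions, and the coefficient of $m^k$ is $p(\nabla f/f)$. By Schur's lemma $L$ acts on $E_{m\lambda}$ as a scalar. So the value of this polynomial at each $m\geq1$ is a constant function, and therefore all its coefficients are constant. For $L=\Delta$ the polynomial is $-m^2|\lambda|^2-2m\langle\lambda,\rho\rangle$, which gives the last claim.
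\end{proof}

Let $\Gamma$ be the finite group of all $t\in T$ such that $t^\delta=\pm1$ for every root $\delta$. Modulo the center of $G$, it is $\operatorname{Hom}(Q,\{\pm1\})$. For $t\in\Gamma$ the element $t^2$ is central and $\theta(t)=t^{-1}$, so conjugation by $t$ commutes with $\theta$. It therefore induces an isometry
\[
s_t(gK)=tgt^{-1}K
\]
of $M$, which fixes $o$ and has differential $\operatorname{Ad}_t$ there. The map $t^{-1}s_t$ commutes with $G$, so it acts on $E_\lambda$ as a scalar. Since $v_\lambda(o)\neq0$, we get $s_tv_\lambda=v_\lambda$, and thus
\begin{equation}\label{E:st}
s_tw=t^{\nu}w\quad\text{for every $w\in E_\lambda$ of weight $\lambda-\nu$.}
\end{equation}

Fix a primitive element $\sigma\in Q$. Let $\bT^\sigma\subset\bT$ be the identity component of its kernel, let $\bG^\sigma$ be the centralizer of $\bT^\sigma$ in $\bG$, and let $M^\sigma$ be the orbit of $o$ under $G^\sigma=\bG^\sigma\cap G$. If $\sigma$ is not a root, then $G^\sigma=T$. If $\sigma$ is a root, then $G^\sigma=(\bT^\sigma\cap T)\,G_\sigma$, where $G_\delta$ denotes the three-dimensional simple subgroup attached to a root $\delta$.

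Let $E^\sigma\subseteq E_\lambda$ be the sum of the weight spaces with weights in $\lambda+\ZZ\sigma$. It is a weight space of $\bT^\sigma$, so it is preserved by $\bG^\sigma$. The restriction map $r$, from $E^\sigma$ to the $G^\sigma$-finite functions on $M^\sigma$, is $\bG^\sigma$-equivariant.

\begin{lemma}\label{L:torus}
Let $f\in E^\sigma$ be null, with $r(f)\neq0$. Then there is $g\in\bG^\sigma$ such that $r(gf)$ is an eigenvector of $\bT$ and $(gf)(o)\neq0$.
\end{lemma}

\begin{proof}
Let $\Gamma_\sigma=\{t\in\Gamma\mid t^\sigma=1\}$, and let $N$ be the component through $o$ of the common fixed point set of the isometries $s_t$, $t\in\Gamma_\sigma$. By \eqref{E:st} these isometries preserve $f$. So along $N$ the gradient $\nabla f$ is tangent to $N$.

We first describe $N$. Its tangent space at $o$ is $\fa\oplus\bigoplus_{\delta\in R}\fp_\delta$, where $R$ is the set of positive roots which are trivial on $\Gamma_\sigma$. These are the positive roots in $2Q+\ZZ\sigma$, and hence those in $\sigma+2Q$. The sum and the difference of two of them lie in $2Q$, so neither is a root. It follows that the roots in $R$ are mutually orthogonal, and that the groups $G_\delta$, $\delta\in R$, commute. Let $\fa_0\subseteq\fa$ be the common kernel of the roots in $R$, and let $S_\delta=G_\delta/(G_\delta\cap K)^0$, a round $2$-sphere. The orbit map through $o$ gives a surjective local isometry
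\[
\pi:\fa_0\times\prod_{\delta\in R}S_\delta\longrightarrow N,
\]
which is equivariant for $\fa_0\times\prod G_\delta$. Note that $M^\sigma\subseteq N$, so $f\circ\pi\neq0$.

Next we determine $f\circ\pi$. Write a tangent vector of $N$ as $\xi=\xi_0+\sum_\delta\xi_\delta$, according to the product. Let $e_\delta\in\fa$ be a unit vector orthogonal to $\ker\delta$. If $\xi$ is real, an element of $G$ moves it to $\xi_0+\sum|\xi_\delta|e_\delta\in\fa$. Hence every $K$-invariant polynomial $p$ satisfies
\[
p(\xi)=p\Big(\xi_0+\sum_{\delta\in R}\sqrt{\langle\xi_\delta,\xi_\delta\rangle}\,e_\delta\Big).
\]
The right hand side is a polynomial in $\xi$, since $p|_\fa$ is invariant under the reflections in the roots. So the identity also holds for complex $\xi$. By Chevalley's restriction theorem, the common level sets of the polynomials $p$ in $\fa\otimes\CC$ are finite. Take $\xi=\nabla f/f$. Then Lemma \ref{L:symbols} shows that $\xi_0$ and all $\langle\xi_\delta,\xi_\delta\rangle$ are locally constant where $f\neq0$. By analyticity, $f\circ\pi$ is the product of an exponential function on $\fa_0$ and a function $u$ on $\prod S_\delta$ which satisfies the equations of Lemma \ref{L:spheres}. The function $u$ is a polynomial because $f$ is $G$-finite. Therefore
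\begin{equation}\label{E:product}
f\circ\pi=c\,e^{\alpha}\prod_{\delta\in R}\ell_\delta^{a_\delta},\qquad \alpha\in\fa_0^*\otimes\CC .
\end{equation}

Suppose that $\sigma$ is not a root, so that $M^\sigma=To$. Write $f=\sum_jw_j$, with $w_j$ of weight $\lambda-j\sigma$. Then
\[
f(\exp(Y)o)=e^{-\lambda(Y)}\sum_jw_j(o)e^{j\sigma(Y)},\qquad Y\in\fa\otimes\CC .
\]
If two of the numbers $w_j(o)$ were non-zero, this function would vanish on an affine hyperplane parallel to $\ker\sigma$. By \eqref{E:product}, its zero set is a countable union of hyperplanes parallel to kernels of roots. Then $\sigma$ would be proportional to a root and, being primitive, it would be a root. So exactly one $w_j(o)$ is non-zero, and we can take $g=e$.

Suppose that $\sigma$ is a root. Changing its sign if necessary, $\sigma\in R$. Since $\bT^\sigma$ acts on $E^\sigma$ by a character, $r(f)$ is determined by the pull-back of $f$ to $S_\sigma$. By \eqref{E:product}, this pull-back is a non-zero multiple of $\ell_\sigma^{a_\sigma}$. Choose coordinates on $\RR^3\supset S_\sigma$ in which $T\cap G_\sigma$ rotates the $(x_1,x_2)$-plane. The base point lies on the equator, since its orbit is a geodesic. The complexification of $G_\sigma$ is transitive on isotropic lines, so it contains an element $g$ which takes $\ell_\sigma$ to a multiple of $x_1+ix_2$. This $g$ has the required properties.
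\end{proof}

\subsection{The general case}

\begin{proposition}\label{P:null}
Every null function is extremal.
\end{proposition}

\begin{proof}
Suppose not. Among the $\bG$-orbits of null functions in $\PP(E_\lambda)$ other than $\OO_0$, choose an orbit $\OO$ of least dimension. Its closure is $\overline{\OO}=\OO\cup\OO_0$, and $\dim\OO>\dim\OO_0$.

We first find a point of $\OO$ to which Lemma \ref{L:torus} applies. Let $U$ be the sum of the weight spaces of $E_\lambda$ other than $\CC v_\lambda$, and regard $v_\lambda+U$ as an affine chart of $\PP(E_\lambda)$. In this chart $\bT$ acts linearly, with weights $-\nu$ where $0<\nu\in Q$. In particular a one-parameter subgroup of $\bT$ contracts the chart to $v_\lambda$. Let $U'\subseteq U$ be a $\bT$-invariant complement of the tangent space of $\OO_0$ at $v_\lambda$, and put
\[
Z=\overline{\OO}\cap(v_\lambda+U').
\]
This set is closed in the chart and $\bT$-invariant. It contains $v_\lambda$ and is cut out of $\overline\OO$ by $\dim\OO_0$ equations, so $\dim Z\geq1$. By transversality $v_\lambda$ is an isolated point of $Z\cap\OO_0$, and by the contraction it is the only point.

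Take $z\in Z$ different from $v_\lambda$. The weights which occur in $z-v_\lambda$, for the action on the chart, span a pointed rational cone. Choose an extremal ray of this cone, and a one-parameter subgroup of $\bT$ which pairs to zero with the ray and positively with the rest of the cone. The limit of $z$ under this subgroup is a point of $Z$ of the form
\[
f=v_\lambda+\sum_{j\geq1}u_j,\qquad u_j\text{ of weight }\lambda-j\sigma,
\]
where $\sigma\in Q$ is primitive and not all $u_j$ vanish. Thus $[f]\in\OO$ and $f\in E^\sigma$. Also $r(f)\neq0$, because its part of weight $\lambda$ is $r(v_\lambda)\neq0$.

The orbit $\bG^\sigma[f]$ is closed in $\OO$, by a standard argument (cf. \cite{Richardson}). Indeed, let $y\in\OO$ be fixed by $\bT^\sigma$. The surjection $\g\otimes\CC\to T_y\OO$ remains surjective on the vectors fixed by the torus $\bT^\sigma$. So every $\bG^\sigma$-orbit in the fixed point set of $\bT^\sigma$ in $\OO$ is open in that set, and therefore also closed.

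Now take $g\in\bG^\sigma$ as in Lemma \ref{L:torus}, and write $gf=\sum_jw_j$ with $w_j$ of weight $\lambda-j\sigma$. Exactly one of the restrictions $r(w_j)$ is non-zero.

Assume that at least two of the $w_j$ are non-zero. Then the first or the last of them, call it $w$, satisfies $r(w)=0$. The point $[w]$ is in the closure of $\bT[gf]\subseteq\bG^\sigma[f]$. It is not in $\bG^\sigma[f]$, since $r$ is equivariant and $r(f)\neq0$. Hence $[w]\notin\OO$, and so $w$ is an extremal weight vector. By \eqref{E:nonzero} we have $w(o)\neq0$, which contradicts $r(w)=0$.

Hence $w=gf$ is a weight vector, of weight $\nu$ say, and $w(o)\neq0$. By \eqref{E:st} it is an eigenvector of $s_t$ for every $t\in\Gamma$, and evaluation at $o$ shows that the eigenvalue is $1$. Since no root lies in $2Q$, the vectors of $\fp$ fixed by $\Gamma$ are those of $\fa$. So $\nabla w(o)\in\fa\otimes\CC$, and
\[
\langle\nabla w,\nabla w\rangle(o)=-|\nu|^2w(o)^2 .
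\]
Lemma \ref{L:symbols} gives $|\nu|=|\lambda|$. By fact (4), $w$ is extremal. This contradicts $[w]\in\OO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:eigen}]
The formula
\[
\Delta f^m=mf^{m-1}\Delta f+m(m-1)f^{m-2}\langle\nabla f,\nabla f\rangle
\]
shows that \eqref{E:eigen} holds if and only if $f$ and $f^2$ are eigenfunctions, and that in this case all powers of $f$ are eigenfunctions. Since $v_\lambda^2=v_{2\lambda}$, extremal functions satisfy \eqref{E:eigen}.

Conversely, let $f$ satisfy \eqref{E:eigen}. In the notation of Lemma \ref{L:powers}, we have $f^m=p_m$ for $m\geq2$. So $p_2^m=p_{2m}$, and by \eqref{E:top} also $p_2^{*m}=p_{2m}$, for all $m\geq1$. Thus in the domain $(\CC[M],*)$ the non-zero elements $f_\lambda^{*2}$, $\lambda\in D_0$, have the same power sums as the single element $p_2$. If there were more than one of them, Newton's identities would force their product to vanish. Hence $D_0=\{\lambda\}$, and $f^{2m}\in E_{2m\lambda}$ for all $m$. By Proposition \ref{P:null} the function $f^2$ is extremal, and by Lemma \ref{L:factors} so is $f$.
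\end{proof}

\section{Generators of Laplacian algebras}\label{sec:algebras}

Let $A\subseteq\RR[M]$ be a Laplacian algebra and $A_\CC\subseteq\CC[M]$ its complexification. It contains the projections of its elements to the eigenspaces of $\Delta$. An eigenspace can contain functions of different degrees, and we first show that $A_\CC$ is compatible with the finer decomposition by types. We write $(\cdot,\cdot)$ for the Hermitian $L^2$-product.

\begin{lemma}\label{L:pure}
The algebra $A_\CC$ is spanned by pure functions.
\end{lemma}

\begin{proof}
Let $f\in A_\CC$ be a non-zero element of an eigenspace $E$ of $\Delta$. Since $E$ is finite dimensional, it is enough to find a pure function in $A_\CC\cap E$ which is not orthogonal to $f$.

Let $D_0$ and $p_m$ be as in Lemma \ref{L:powers}, so that $p_m\in A_\CC$ for $m\geq2$. Let $u_m\in A_\CC$ be the projection of $p_{m+1}\overline{p_m}$ to $E$. For $e\in E_\nu\subseteq E$ we have
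\[
(u_m,e)=(p_{m+1},p_me)=\sum_{\lambda,\mu\in D_0}\big(f_\lambda^{*(m+1)},\,f_\mu^{*m}\,e\big).
\]
By fact (2), a term of this sum vanishes unless $\lambda+m(\lambda-\mu)$ is a weight of $E_\nu$. Fix $m$ so large that this forces $\lambda=\mu$, for each of the finitely many $\nu$. Then it also forces $\lambda\leq\nu$. Since $|\lambda+\rho|=|\nu+\rho|$, fact (3) gives $\lambda=\nu$. So only terms with $\lambda=\mu=\nu$ survive. Hence $u_m\in\bigoplus_{\lambda\in D_0}E_\lambda$ is pure, and
\[
(u_m,f)=\sum_{\lambda\in D_0}\big\|f_\lambda^{*(m+1)}\big\|^2>0.\qedhere
\]
\end{proof}

\begin{proposition}\label{P:generators}
There are pure functions $f_1,\dots,f_n\in A$, of degrees $d_1,\dots,d_n>0$, with the following property. Give the variable $y_i$ the degree $d_i$. Then every homogeneous function of degree $d$ in $A_\CC$ equals $P(f_1,\dots,f_n)$ for a polynomial $P\in\CC[y_1,\dots,y_n]$ of degree at most $d$.
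\end{proposition}

\begin{proof}
By Lemma \ref{L:pure} we have $\CC[M]=A_\CC\oplus A_\CC^\perp$, and both summands are spanned by pure functions. Since $A_\CC$ is an algebra closed under conjugation, multiplication by its elements preserves both summands. By \eqref{E:top} the same is true for the product $*$.

Let $A_+\subset A_\CC$ be the span of the homogeneous elements of positive degree. It is spanned by real pure functions. The algebra $(\CC[M],*)$ is Noetherian, so the ideal generated in it by $A_+$ is generated by finitely many real pure functions $f_1,\dots,f_n\in A_+$.

A homogeneous $f\in A_+$ of degree $d$ can thus be written as $f=\sum_if_i*h_i$, with $h_i$ zero or homogeneous of degree $d-d_i$. After projecting this equation to $A_\CC$ we may assume that $h_i\in A_\CC$. By \eqref{E:top}, the function $f-\sum_if_ih_i$ is a sum of homogeneous elements of $A_\CC$ of degree less than $d$. The result follows by induction on $d$.
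\end{proof}

\section{Asymptotic cones and homogeneity}\label{sec:hom}

\subsection{The asymptotic cone of the generators}

Fix $f_1,\dots,f_n$ as in Proposition \ref{P:generators}. Let $V_i$ be the sum of all $E_\lambda$ with the same type as $f_i$, and put
\[
V=V_1\oplus\dots\oplus V_n,\qquad \mathbf f=(f_1,\dots,f_n)\in V .
\]
We grade the polynomial algebra $\CC[V]$ by giving the linear forms on $V_i$ the degree $d_i$. This grading is $G$-invariant.

Let $I\subseteq\CC[V]$ be the ideal of polynomials vanishing on the orbit $G\mathbf f$. The homogeneous parts of top degree of the elements of $I$ span an ideal $I_\infty$. Every non-zero homogeneous element of $I_\infty$ is the top part of an element of $I$. Let $C\subseteq V$ be the zero set of $I_\infty$.

\begin{lemma}\label{L:limit}
Let $\mathbf h=(h_1,\dots,h_n)\in C$, and let $A_{\mathbf h}\subseteq\CC[M]$ be the algebra generated by $1,h_1,\dots,h_n$ under the ordinary product. Then:
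\begin{enumerate}
\item If $P\in\CC[y_1,\dots,y_n]$ is homogeneous of degree $d$, then $P(\mathbf h)$ is zero or homogeneous of degree $d$.
\item The ordinary product and the product $*$ coincide on $A_{\mathbf h}$.
\item $A_{\mathbf h}$ is spanned by pure functions.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be homogeneous of degree $d$. For a type $\tau$ of degree $d'$, let $\operatorname{pr}_\tau$ be the projection of $\CC[M]$ onto the sum of the $E_\lambda$ of type $\tau$. If $d'>d$, then $\operatorname{pr}_\tau P(\mathbf h)=0$ by \eqref{E:top}. So let $d'\leq d$.

By Lemma \ref{L:pure} and Proposition \ref{P:generators}, we have $\operatorname{pr}_\tau P(\mathbf f)=P'(\mathbf f)$ for a polynomial $P'$ of degree at most $d'$. The polynomial map
\[
V\to\CC[M],\qquad \mathbf w\mapsto\operatorname{pr}_\tau P(\mathbf w)-P'(\mathbf w)
\]
is $G$-equivariant and vanishes at $\mathbf f$, so its coordinates belong to $I$. They have degree at most $d$, and therefore their parts of degree $d$ vanish on $C$. This gives
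\[
\operatorname{pr}_\tau P(\mathbf h)=P'_d(\mathbf h),
\]
where $P'_d$ is the part of degree $d$ of $P'$. The right hand side lies in $A_{\mathbf h}$, and it is zero if $d'<d$. This proves (1) and (3). Statement (2) follows from (1) and \eqref{E:top}.
\end{proof}

\begin{proposition}\label{P:nullcone}
Let $\mathbf h\in C$ satisfy $h_1(o)=\dots=h_n(o)=0$. Then every $K$-invariant polynomial on $V$ without constant term vanishes at $\mathbf h$.
\end{proposition}

\begin{proof}
We may assume $\mathbf h\neq0$. For each non-zero $h_i$, write $h_i=\sum_\lambda h_{i,\lambda}$ with $0\neq h_{i,\lambda}\in E_\lambda$. The function $h_i$ is pure. So Lemma \ref{L:powers} and Lemma \ref{L:limit}(3) show that the power sums $\sum_\lambda h_{i,\lambda}^{*m}$ belong to $A_{\mathbf h}$ for all $m\geq1$. Let $e_{i,k}$ be the $k$-th elementary symmetric function of the components $h_{i,\lambda}$, formed with the product $*$. By Newton's identities and Lemma \ref{L:limit}(2), we have $e_{i,k}\in A_{\mathbf h}$.

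In particular, the $*$-product $z$ of all the functions $h_{i,\lambda}$, over all $i$ and $\lambda$, belongs to $A_{\mathbf h}$. It is a non-zero element of a single space $E_\nu$, and $z^m=z^{*m}\in E_{m\nu}$ by Lemma \ref{L:limit}(2). So $z$ is null, and by Proposition \ref{P:null} it is extremal. By Lemma \ref{L:factors}, there is one $g_0\in\bG$ such that every $h_{i,\lambda}$ is a multiple of $g_0v_\lambda$.

On the functions $g_0v_\lambda$ the two products agree. Hence $e_{i,k}(o)$ is the $k$-th elementary symmetric function of the numbers $h_{i,\lambda}(o)$. On the other hand, for $k\geq1$ the function $e_{i,k}$ is homogeneous of positive degree. By Lemma \ref{L:limit}(1) it is a polynomial in $h_1,\dots,h_n$ without constant term, so $e_{i,k}(o)=0$. We conclude that
\begin{equation}\label{E:vanish}
h_{i,\lambda}(o)=0\quad\text{for all $i$ and $\lambda$.}
\end{equation}

Now decompose each $V_i$ into its irreducible summands, so that $V=E_{\lambda_1}\oplus\dots\oplus E_{\lambda_s}$ and $\mathbf h=(c_1g_0v_{\lambda_1},\dots,c_sg_0v_{\lambda_s})$. It is enough to consider a $K$-invariant polynomial $p$ which has ordinary degree $m_j$ in the $j$-th summand, for each $j$, with not all $m_j$ zero. The two functions
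\[
\phi(g)=p(gv_{\lambda_1},\dots,gv_{\lambda_s}),\qquad \psi(g)=\prod_j\big((gv_{\lambda_j})(o)\big)^{m_j}
\]
on $\bG$ are invariant under left translation by $\bK$. Under right translation by $\bB$, both transform by the character $\sum_j m_j\lambda_j$. Since $\bK\bB$ is dense and $\psi(e)=1$, we get $\phi=\phi(e)\psi$. Therefore
\[
p(\mathbf h)=\phi(e)\prod_j\big((c_jg_0v_{\lambda_j})(o)\big)^{m_j},
\]
which is zero by \eqref{E:vanish}.
\end{proof}

\subsection{Homogeneity}

\begin{proof}[Proof of Theorem \ref{T:algebra}]
Since $f_1,\dots,f_n$ generate $A$, the group $H$ is the stabilizer of $\mathbf f$ in $G$. Consider the algebra homomorphism
\[
\Phi:\CC[V]^K\to\CC[M]^H,\qquad \Phi(p)(gK)=p(g^{-1}\mathbf f).
\]
It vanishes on $I^K$. The linear form $\epsilon_i(\mathbf w)=w_i(o)$ is $K$-invariant of degree $d_i$, and $\Phi(\epsilon_i)=f_i$.

The map $\Phi$ is surjective. Indeed, the functions $g\mapsto p(g^{-1}\mathbf f)$ with $p\in\CC[V]$ form an algebra of $G$-finite functions on $H\backslash G$. This algebra is invariant under right translations and separates points. It is closed under conjugation because $\mathbf f$ is real. By the Stone--Weierstrass and Peter--Weyl theorems, it contains all $G$-finite functions on $H\backslash G$. Averaging over $K$ gives the claim.

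By Proposition \ref{P:nullcone} and the Nullstellensatz, every homogeneous $p\in\CC[V]^K$ of positive degree has a power in $I_\infty+\sum_i\epsilon_i\,\CC[V]$. Averaging over $K$, we see that this power lies in the ideal
\[
J=I_\infty^K+\sum_i\epsilon_i\,\CC[V]^K
\]
of $\CC[V]^K$. The algebra $\CC[V]^K$ is finitely generated, so $\CC[V]^K/J$ is finite dimensional. Choose homogeneous invariants $q_1,\dots,q_l$ which span this quotient.

We show by induction on the degree that $\Phi(p)\in\sum_jA_\CC\,\Phi(q_j)$ for every homogeneous $p\in\CC[V]^K$. If $p$ has degree $d$, write
\[
p=\sum_jc_jq_j+p'+\sum_i\epsilon_ir_i ,
\]
where $c_j\in\CC$, and where $p'\in I_\infty^K$ and $r_i\in\CC[V]^K$ are zero or homogeneous of degrees $d$ and $d-d_i$. If $p'\neq0$, it is the top part of an element of $I$, and after averaging it is the top part of an element of $I^K$. Hence $\Phi(p')$ is a sum of images of homogeneous invariants of degree less than $d$. Furthermore $\Phi(\epsilon_ir_i)=f_i\,\Phi(r_i)$. So the induction hypothesis applies to the last two terms.

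Thus $\CC[M]^H$ is a finitely generated $A_\CC$-module. The real and imaginary parts of its generators generate $\RR[M]^H$ over $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $M\to X$ be a manifold submetry, and let $A\subseteq\RR[M]$ be the algebra of functions which are constant on its fibers. By Theorem \ref{T:LMR}, $A$ is a Laplacian algebra which separates the fibers. Let $H$ be the closed subgroup of $G$ which fixes every element of $A$. Then $H$ preserves each fiber.

By Theorem \ref{T:algebra}, every element of $\RR[M]^H$ satisfies a monic equation with coefficients in $A$. So it takes only finitely many values on each fiber. Since $H$ is compact, finitely many elements of $\RR[M]^H$ separate its orbits. Therefore each fiber is a finite union of $H$-orbits, and its connected components are orbits of the identity component of $H$.

If $\fol$ is a singular Riemannian foliation with closed leaves, we apply this to $M\to M/\fol$, whose fibers are connected.
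\end{proof}

\begin{proof}[Proof of Corollaries \ref{C:submersions} and \ref{C:polar}]
The orbits of a compact connected group of isometries form a singular Riemannian foliation, and a Riemannian submersion from $M$ is a manifold submetry. So Corollary \ref{C:submersions} follows from Theorem \ref{T:main}.

In the situation of Corollary \ref{C:polar}, Theorem 1.2 of \cite{LiuRadeschi} says that $\fol$ is the product of a polar foliation of the compact factor and an isoparametric foliation of the Euclidean factor. The first of these has compact leaves, so it is homogeneous by Theorem \ref{T:main}.
\end{proof}

\begin{remark}
Theorem \ref{T:main} also holds for symmetric spaces of compact type and maximal rank which are not simply connected. The group $G$ acts on such a space, and one applies the theorem to the composition of the submetry with the finite universal covering.
\end{remark}

\end{document}
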